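\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Otil}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\rank}{rank}

\title{Fully Dynamic Exact Edge Connectivity of Directed Graphs\\ in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the edge connectivity of a simple $n$-vertex \emph{directed} graph can be maintained exactly, under arc insertions and deletions, in $\Otil(n^{2-1/60})$ amortized time per update. The algorithm is randomized, tolerates an adaptive adversary, and needs no bound on the connectivity. With $\Otil(n^{2-1/120})$ amortized update time, and against an oblivious adversary, it also reports the two sides of a minimum cut. To our knowledge, nothing better than recomputation, which takes $\Omega(n^2)$ time on dense graphs, was known for unrestricted connectivity.
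\end{abstract}

\section{Introduction}

The edge connectivity $\lambda(G)$ of a directed graph $G=(V,E)$ is the least number of arcs that must be deleted so that $G$ is no longer strongly connected. Its study goes back to Edmonds' theorem on disjoint branchings~\cite{Edm73} and to the flow algorithms of Even and Tarjan~\cite{ET75}. For a graph with $n$ vertices and $m$ arcs, Gabow~\cite{Gab95} computes it in $\Otil(m\lambda)$ time,\footnote{The notation $\Otil(\cdot)$ suppresses factors polylogarithmic in $n$.} and Chekuri and Quanrud~\cite{CQ21} need $\Otil(n^2)$ time when the graph is simple. See~\cite{CLN21} for weighted graphs.

In the \emph{fully dynamic} problem, arcs are inserted and deleted online, and $\lambda(G)$ must be reported after each update. Any static algorithm spends $\Omega(m)$ time per update, so the first question is whether one can avoid reading the whole graph again. For undirected graphs this was asked by Thorup~\cite{Tho07} and answered by Goranci, Henzinger, Nanongkai, Saranurak, Thorup and Wulff-Nilsen~\cite{GHN23}, who achieved $\Otil(n)$ update time on simple graphs.

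The directed problem is harder. Telling $\lambda(G)=0$ from $\lambda(G)\ge1$ is already dynamic strong connectivity. For that problem, a combinatorial algorithm with truly subquadratic update and query time and truly subcubic preprocessing would refute the combinatorial Boolean matrix multiplication conjecture~\cite{AV14}. Algebraic algorithms do maintain strong connectivity in subquadratic time~\cite{San04,KS23}. However, the matrices that encode connectivity up to $\lambda$ have order $n\lambda$~\cite{AJ23}, and for $\lambda\ge\sqrt n$ this is too large for the known dynamic matrix algorithms~\cite{BNS19}. As far as we know, it has remained open whether exact directed edge connectivity admits update time $O(n^{2-\eps})$ for some constant $\eps>0$.

We show that it does. Throughout, a digraph is \emph{simple} if it has no loops and no parallel arcs. The arcs $(u,v)$ and $(v,u)$ may both be present.

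\begin{theorem}\label{thm:main}
The edge connectivity of a simple $n$-vertex digraph can be maintained under arc insertions and deletions in $\Otil(n^{2-1/60})$ amortized update time, after polynomial preprocessing. Each answer is correct with high probability, also against an adaptive adversary.
\end{theorem}

The same holds for the rooted connectivity from a fixed vertex $r$. By Edmonds' theorem, this is the maximum number of arc-disjoint spanning out-arborescences rooted at $r$. At a slightly higher cost we can also exhibit a cut.

\begin{theorem}\label{thm:report}
There is a fully dynamic algorithm for simple $n$-vertex digraphs, with polynomial preprocessing and $\Otil(n^{2-1/120})$ amortized update time, that outputs after each update a set $\emptyset\ne X\subsetneq V$ with exactly $\lambda(G)$ outgoing arcs. Each answer is correct with high probability against an oblivious adversary.
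\end{theorem}

Both algorithms use fast matrix multiplication. Their update times are below $m$ only for dense graphs.

\subsection{Our Techniques}

Our separate treatment of singleton cuts follows Goranci et al.~\cite{GHN23}, who build on~\cite{KT19,GNT20}. They leave singleton cuts to a counter for the minimum degree $\delta$. In a simple graph the remaining minimum cuts have large sides, so about $n/\delta$ representatives, each described up to connectivity $\delta$, suffice to capture them. The resulting \emph{non-singleton minimum cut (NMC) sparsifier} has size $\Otil(n)$ whatever $\delta$ is. Their randomized algorithm keeps it implicit in linear sketches and reveals only the connectivity, which makes adaptivity harmless.

The representatives in~\cite{GHN23} are obtained by contraction, and this step does not carry over. Take two large complete digraphs $G_1,G_2$ and some further vertices, each with arcs from all of $G_2$ and to all of $G_1$. All degrees are now large, but none of these arcs leaves a set that contains $G_1$ and avoids $G_2$. The further vertices can therefore hold an arbitrary flow instance from $G_1$ to $G_2$. The counting does survive: a random set of $\Otil(n/\delta)$ sinks hits the sink side of a cut of size less than $\delta$, as in the static algorithm of~\cite{CQ21}. We attach about $\delta$ \emph{ports} to each of these sinks, $\Otil(n)$ in total. The place of the sparsifier is taken by the transfer matrix between the ports in a random linear network code. We call it the \emph{NMC sketch}. Connectivities are ranks of its submatrices, as in the work of Cheung, Lau and Leung~\cite{CLL13}, and a single code serves all sinks.

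The sketch has order $\Otil(n)$, but it is defined by a linear system of order $\Theta(n^2)$. Two ingredients let us maintain it.

The first is combinatorial. We assign capacities to the vertices, of total size $O(n^{5/3})$, that do not decrease the edge connectivity of \emph{any} pair. The capacities are read off a maximal packing of paths of length two, and an update changes them by $O(1)$ in total, amortized. It is known that a single flow in a simple graph can be made sparse~\cite{ET75,KL98}. Our lemma gives one assignment that works for all flows and is stable under updates. A vertex of capacity $\kappa$ needs only $\kappa$ coordinates in the code, an idea that appears in~\cite{GS13,AJ23}.

The second is algebraic. We use Cauchy coefficients at the vertices, so that the system has displacement rank $O(n)$ in the sense of~\cite{KKM79,GKO95}. Up to a known factor, each off-diagonal entry of its solution matrix is then an inner product of two vectors of length $O(n)$. Thanks to the capacities, we only have to store slightly more than $n^{5/3}$ of these vectors, and can recover the others on demand. Updates are kept aside, as in Sankowski's lazy inverse~\cite{San04}, and applied in batches of slightly fewer than $n$. A batch takes subcubic time by rectangular matrix multiplication.

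\subsection{Related Work}

For undirected graphs, Thorup~\cite{Tho07} maintains polylogarithmic edge connectivity in $\Otil(\sqrt n)$ update time. The bounds of~\cite{GHN23} for unrestricted connectivity were improved by de Vos and Christiansen~\cite{dVC25} in the deterministic case. Kenneth-Mordoch and Krauthgamer~\cite{KK26} recently obtained $\Otil(n^{12/13})$ update time on simple graphs. Exact vertex connectivity under insertions is studied in~\cite{AHKR26}.

For directed graphs, Sankowski~\cite{San04} maintains reachability through a dynamic matrix inverse, and van den Brand, Nanongkai and Saranurak~\cite{BNS19} gave faster algorithms for that primitive. Karczmarz and Smulewicz~\cite{KS23} treat strongly connected components. Under the OMv conjecture, strong connectivity requires $n^{1-o(1)}$ time per update even after polynomial preprocessing~\cite{HKNS15}. This lower bound applies to our problem as well.

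\section{Preliminaries}

Let $G=(V,E)$ be a simple digraph on a fixed set of $n$ vertices, where $n$ exceeds a suitable constant. For $s\neq t$, let $\lambda(s,t)\le n-1$ be the maximum number of arc-disjoint $s$--$t$ paths. Fix a root $r\in V$ and put $\lambda_r=\min_{t\ne r}\lambda(r,t)$. By Menger's theorem, $\lambda_r$ is the least number of arcs leaving a set $X$ with $r\in X\ne V$. Hence $\lambda(G)$ is the smaller of the values $\lambda_r$ in $G$ and in its reverse, and it suffices to maintain $\lambda_r$. We write $\delta$ for the minimum in-degree of a vertex other than $r$, so $\lambda_r\le\delta$.

A large constant $\gamma$ controls the error probability. All matrices are over a prime field $\FF$ of size $\Theta(n^{\gamma+8})$, whose operations take $\Otil(1)$ time. We write $M[A,A']$ for the submatrix with rows $A$ and columns $A'$. We use two classical facts. First, a square Cauchy matrix $\big(1/(z_i-z'_j)\big)_{i,j}$ is nonsingular if all the $z_i$ and $z'_j$ are distinct. Second, a nonzero polynomial of degree $d$ vanishes with probability at most $d/(|\FF|-1)$ when its variables are independent uniform nonzero elements of $\FF$ (the Schwartz--Zippel lemma).

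Matrices of order $n$ can be multiplied and inverted in $O(n^{2.38})$ time. Within the same time one can compute the rank $\rho$ of a matrix $T$, together with invertible $P,Q$ such that $PTQ=I_\rho\oplus0$~\cite{IMH82}. Let $\omega(a)$ be the exponent of multiplying an $n^a\times n$ matrix by an $n\times n$ matrix. This exponent is invariant under permuting the three dimensions.

\begin{theorem}[\cite{LR83,LU18}]\label{thm:rect}
The function $\omega(\cdot)$ is convex, $\omega(3/2)<2.797$, and $\omega(2)<3.252$.
\end{theorem}

We fix $\eps=1/60$. Theorem~\ref{thm:rect} gives
\begin{equation}\label{eq:omega}
\omega(5/3+\eps)<2.964<3-2\eps .
\end{equation}

\section{Randomized Algorithm with \texorpdfstring{$\Otil(n^{2-1/60})$}{Subquadratic} Update Time}

This section contains the proof of Theorem~\ref{thm:main}. After two simple tools, we develop the vertex capacities, the sketch and its dynamic version, and then combine them.

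\subsection{Algorithmic Tools}

\paragraph{Sampling Sinks for Non-singleton Cuts.}
Order $V\setminus\{r\}$ uniformly at random. Give the vertex $t$ in position $i$ the \emph{budget}
\[
L_t=\min\{n,\lceil \gamma n\ln n/i\rceil\},
\]
and set $L_r=n$. The budgets are positive and sum to $O(n\log^2n)$. For $t\ne r$ let $\rho_t=\min\{L_t,\lambda(r,t)\}$.

\begin{lemma}\label{lem:sample}
For a fixed graph $G$, with probability $1-O(n^{-\gamma})$,
\begin{equation}\label{eq:answer}
\lambda_r=\min\big(\{\delta\}\cup\{\rho_t : t\ne r,\ \rho_t<L_t\}\big).
\end{equation}
\end{lemma}
\begin{proof}
If $\rho_t<L_t$, then $\rho_t=\lambda(r,t)$. So the right side is at least $\lambda_r$, with equality if $\lambda_r=\delta$. Suppose that $\lambda_r<\delta$, and fix a nonempty set $C\not\ni r$ entered by exactly $\lambda_r$ arcs. As $G$ is simple, at least $|C|(\delta-|C|+1)$ arcs enter $C$. This number is at least $\delta$ when $|C|\le\delta$, and so $|C|>\delta$. The first $\lfloor\gamma n\ln n/\delta\rfloor$ positions therefore miss $C$ with probability $O(n^{-\gamma})$. A vertex $t\in C$ in one of these positions has $\lambda(r,t)=\lambda_r<\delta\le L_t$.
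\end{proof}

\paragraph{Rank under Rank-One Updates.}
The next lemma is standard (compare~\cite{FF09}), and we include its short proof.

\begin{lemma}\label{lem:rankone}
Let $T$ be an $L\times L$ matrix that is initially zero. Under updates $T\gets T+pq$, where $p$ is a column vector and $q$ a row vector, the rank of $T$ and a basis of its left kernel can be maintained with $O(L^2)$ field operations per update.
\end{lemma}
\begin{proof}
We keep an invertible matrix $H$ and the product $R=HT$, such that the nonzero rows of $R$ have distinct \emph{leading positions}, that is, columns of their first nonzero entry. A zero row has leading position $\infty$. The rank is the number of nonzero rows of $R$, and the rows of $H$ that correspond to zero rows of $R$ form a basis of the left kernel.

After an update we have $HT=R+p'q$ with $p'=Hp$. Assume $p'\ne0$. Among the indices with $p'_i\ne0$, let $i^*$ have the largest leading position in $R$. Subtract multiples of row $i^*$ from the other rows of $H$, $R$ and $p'$ so that only entry $i^*$ of $p'$ stays nonzero. This changes no leading position in $R$. Now add $p'_{i^*}q$ to row $i^*$ of $R$. While this row is nonzero and shares its leading position with another row, cancel its leading entry using that row, and do the same operation on $H$. We perform $O(L)$ row operations in all.
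\end{proof}

\subsection{Fully Dynamic Vertex Capacities}

The maximum flows of a simple digraph may together use $\Theta(n^2)$ arcs. Nevertheless, they all fit into vertex capacities of much smaller total size.

\begin{theorem}\label{thm:cap}
There are a bound $D=O(n^{5/3})$ and a deterministic algorithm that, for a simple digraph which starts empty and undergoes arc updates, maintains integers $\kappa(v)\in[1,n]$ with the following properties.
\begin{enumerate}
\itemsep0em
\item $\sum_v\kappa(v)\le D$.
\item For all $s\ne t$ there are $\lambda(s,t)$ arc-disjoint $s$--$t$ paths such that every vertex $v$ is an inner vertex of fewer than $\kappa(v)$ of them.
\item Over the first $i$ updates, the absolute changes of the values $\kappa(v)$ sum to at most $12i$.
\end{enumerate}
Initialization takes $O(n^3)$ time, and an update takes $O(n^{5/3})$ time.
\end{theorem}

Let $k=\lceil n^{2/3}\rceil$ and $c=\lceil3n/k\rceil$.

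\begin{definition}[Wedge Packing]
A \emph{wedge} is a triple $(a,v,b)$ of distinct vertices with $(a,v),(v,b)\in E$. It has \emph{first arc} $(a,v)$, \emph{second arc} $(v,b)$, \emph{end pair} $(a,b)$ and \emph{midpoint} $v$. A \emph{packing} is a set $\cW$ of wedges in which every arc is the first arc of at most $k$ wedges and the second arc of at most $k$ wedges, and every ordered pair is the end pair of at most $c$ wedges. We write $\mu(v)$ for the number of wedges of $\cW$ with midpoint $v$.
\end{definition}

\begin{lemma}[Routing]\label{lem:route}
Let $\cW$ be an inclusion-wise maximal packing. For all $s\ne t$ there are $\lambda(s,t)$ arc-disjoint $s$--$t$ paths such that every vertex $v$ is an inner vertex of at most $2k+\mu(v)/k$ of them.
\end{lemma}
\begin{proof}
We identify an integral flow with its set of arcs $F$, and write $\ell(x)$ for the number of arcs of $F$ leaving $x$. Among the maximum $s$--$t$ flows, choose $F$ with the fewest arcs and, subject to that, with $\sum_x\ell(x)^2$ minimum.

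In the residual graph, give unused arcs cost $1$ and reversals of used arcs cost $-1$. Since $|F|$ is minimum, there is no negative cycle. Hence there are integer potentials $\pi$ with
\begin{equation}\label{eq:pot}
\pi(y)\ge\pi(x)+1\ \text{ for }(x,y)\in F,\qquad
\pi(y)\le\pi(x)+1\ \text{ for }(x,y)\in E\setminus F.
\end{equation}
So $F$ is acyclic and splits into $\lambda(s,t)<n$ paths, along each of which $\pi$ strictly increases.

Suppose that $\ell(v)>2k+\mu(v)/k$ for some $v\notin\{s,t\}$, and let $h=\pi(v)$. Define
\[
\alpha(a)=|\{(a,x)\in F:\pi(a)<h\le\pi(x)\}|,\qquad
\beta(b)=|\{(x,b)\in F:\pi(x)\le h<\pi(b)\}|.
\]
Each path contributes at most one to each of the following sums, so
\begin{equation}\label{eq:levels}
\sum_a\alpha(a)<n,\qquad\sum_b\beta(b)<n,\qquad\sum_{x:\,\pi(x)=h}\ell(x)<n.
\end{equation}

Call $a$ a \emph{good predecessor} if $(a,v)\in F$, this arc is the first arc of fewer than $k$ wedges of $\cW$, and $\alpha(a)\le n/k$. Since $G$ is simple, $\ell(v)$ vertices meet the first condition. At most $\mu(v)/k$ of them fail the second, and fewer than $k$ fail the third. So there are more than $k$ good predecessors. Symmetrically, there are more than $k$ \emph{good successors} $b$: vertices for which $(v,b)\in F$ is the second arc of fewer than $k$ wedges of $\cW$, and $\beta(b)\le n/k$.

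Fix a good predecessor $a$. Fewer than $k$ wedges of $\cW$ start with $(a,v)$, so there is a good successor $b$ with $(a,v,b)\notin\cW$. This triple is a wedge, because $\pi(a)<h<\pi(b)$. Neither of its arcs prevents us from adding it to $\cW$. By maximality, $(a,b)$ is the end pair of $c$ wedges of $\cW$. These have $c$ distinct midpoints $x$, which we sort into three kinds.
\begin{itemize}
\itemsep0em
\item At most $\alpha(a)\le n/k$ midpoints have $\pi(x)\ge h$ and $(a,x)\in F$.
\item At most $\beta(b)\le n/k$ midpoints have $\pi(x)\le h$ and $(x,b)\in F$.
\item Let $x$ be any other midpoint. If $\pi(x)>h$, then $\pi(x)\ge\pi(a)+2$, and \eqref{eq:pot} forces $(a,x)\in F$, making $x$ of the first kind. Likewise $\pi(x)<h$ would make $x$ of the second kind. So $\pi(x)=h$, and neither $(a,x)$ nor $(x,b)$ lies in $F$. Replacing $(a,v),(v,b)$ by $(a,x),(x,b)$ gives a maximum flow with equally many arcs, and changes the sum of squares by $2(\ell(x)-\ell(v)+1)$. Hence $\ell(x)\ge\ell(v)-1\ge2k$. By \eqref{eq:levels} there are at most $n/(2k)$ such midpoints.
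\end{itemize}
Altogether $c\le 5n/(2k)$, which contradicts the choice of $c$.
\end{proof}

\begin{lemma}[Recourse and Running Time]\label{lem:pack}
A maximal packing can be maintained in $O(nk)$ time per update, so that each update adds or removes at most $6k$ wedges.
\end{lemma}
\begin{proof}
Each wedge uses one unit of three \emph{resources}: an arc in the first role, an arc in the second role, and an end pair. A resource is \emph{full} if its limit is reached. At most $n$ wedges of $G$ involve a given resource, and they can be listed in $O(n)$ time from the adjacency matrix. We store $\cW$ in a table of size $n^3$ and keep a counter for each resource.

When an arc is inserted, we scan the at most $2n$ new wedges and add each one that fits. At most $2k$ are added.

When an arc is deleted, we remove the at most $2k$ wedges of $\cW$ that contain it. This frees at most $4k$ units of other resources. For each resource concerned, we scan its wedges and add each one that fits. Consider a surviving wedge that was outside $\cW$. One of its resources was full before the deletion. Either that resource is still full or the wedge is scanned, so the new packing is maximal. Every added wedge takes a freed unit of a formerly full resource, so at most $4k$ are added.
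\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
We run Lemma~\ref{lem:pack} and keep for each vertex a value $\hat\mu(v)$, initially zero. If $|\mu(v)-\hat\mu(v)|\ge k$ after an update, we reset $\hat\mu(v)\gets\mu(v)$. Let
\[
\kappa(v)=\min\{n,\ 2k+1+\lceil\hat\mu(v)/k\rceil\}.
\]
Since $\sum_v\mu(v)\le cn^2$, we get $\sum_v\kappa(v)\le D:=(2k+3)n+cn^2/k=O(n^{5/3})$. Either $\kappa(v)=n>\lambda(s,t)$ or $\kappa(v)>2k+\mu(v)/k$, so Property~2 follows from Lemma~\ref{lem:route}. A reset that moves $\hat\mu(v)$ by $d\ge k$ moves $\kappa(v)$ by at most $d/k+1\le2d/k$. At least $d$ wedges with midpoint $v$ were added or removed since the previous reset. Lemma~\ref{lem:pack} now gives Property~3.
\end{proof}

\subsection{The NMC Sketch}

\paragraph{The Network.}
We use a fixed multigraph with \emph{node} set $\cN=\{v^-,v^+:v\in V\}$. Its edges are called \emph{links} and form a set $\cL$ of size at most $2n^2$. There are two kinds:
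\begin{itemize}
\itemsep0em
\item for all distinct $u,v\in V$, the \emph{arc link} $(u,v)$ with tail $u^+$ and head $v^-$;
\item for every $v\in V$, a list of $n$ parallel \emph{lanes} of $v$, with tail $v^-$ and head $v^+$.
\end{itemize}
There are also $n$ \emph{source ports} $\sigma_1,\dots,\sigma_n$, which have head $r^+$ and no tail. Every $t\ne r$ has $L_t$ \emph{sink ports} $\tau_{t,1},\dots,\tau_{t,L_t}$, which have tail $t^-$ and no head.

A \emph{state} is a set of links, called \emph{active}. Given a state and a set $A'$ of sink ports, let $\phi(A')$ be the maximum number of link-disjoint active paths that start at $r^+$ and end at the tails of ports in $A'$, with a different port for each path.

The \emph{state of $G$} consists of the arc links in $E$ and the first $\kappa(v)$ lanes of every vertex $v$. In this state,
\begin{equation}\label{eq:phi}
\phi(\{\tau_{t,1},\dots,\tau_{t,L}\})=\min\{L,\lambda(r,t)\}\qquad\text{for }L\le L_t .
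\end{equation}
Indeed, link-disjoint paths project to arc-disjoint walks of $G$. Conversely, the paths from Property~2 of Theorem~\ref{thm:cap} can be given distinct lanes.

\paragraph{The Matrices.}
Let $\Gamma$ be the set of all ports and nodes, and let $w=|\Gamma|=O(n\log^2n)$. Fix distinct elements $z_e\in\FF$, one for each link and each port. Define a square matrix $K$, indexed by $\cL\cup\Gamma$, as follows.
\begin{itemize}
\itemsep0em
\item $K[e,f]=1/(z_e-z_f)$ if $e$ and $f$ are links or ports, and the head of $e$ is the tail of $f$.
\item $K[e,\nu]=1$ if the link $e$ has head $\nu$, and $K[\nu,e]=1$ if it has tail $\nu$.
\item All other entries are zero. In particular, the diagonal and the block $K[\Gamma,\Gamma]$ vanish.
\end{itemize}
Choose independent uniform nonzero elements $x_e\in\FF$ for $e\in\cL$. Given a state, let $Y$ be the diagonal matrix with entry $y_e=1/x_e$ for every active link $e$, and zero elsewhere. The state is \emph{regular} if $I-YK$, or equivalently $I-KY$, is invertible. In that case we put
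\[
S=K(I-YK)^{-1}=(I-KY)^{-1}K,
\]
so that
\begin{equation}\label{eq:rec}
S=K+KYS=K+SYK .
\end{equation}

\begin{definition}[NMC Sketch]
The \emph{NMC sketch} of a regular state is the $w\times w$ matrix $\Phi=S[\Gamma,\Gamma]$.
\end{definition}

The first lemma is a version of the network coding criterion of~\cite{CLL13}, in which the coefficients at the nodes are fixed Cauchy matrices.

\begin{lemma}[Ranks]\label{lem:rank}
Fix a state, a set $A$ of source ports and a set $A'$ of sink ports. With probability at least $1-4n^2/(|\FF|-1)$ over the $x_e$, the state is regular and $\rank\Phi[A,A']=\min\{|A|,\phi(A')\}$.
\end{lemma}
\begin{proof}
Let $J$ be the set of active links, and let $M=K[J,J]-\mathrm{diag}(x_e)_{e\in J}$. The state is regular if and only if $\det M\ne0$, and $\det M$ is a nonzero polynomial of degree $|J|\le2n^2$. For a regular state, \eqref{eq:rec} gives
\[
\Phi[A,A']=K[A,A']-K[A,J]\,M^{-1}K[J,A'].
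\]
Take $A_0\subseteq A$ and $A_0'\subseteq A'$ of equal size. The Schur complement formula, followed by expansion in the variables $x_e$, yields
\[
\det M\cdot\det\Phi[A_0,A_0']
=\det\begin{pmatrix}K[A_0,A_0']&K[A_0,J]\\K[J,A_0']&M\end{pmatrix}
=\sum_{F\subseteq J}\pm\det K[A_0\cup F,A_0'\cup F]\prod_{e\in J\setminus F}x_e .
\]
Group the rows of $K[A_0\cup F,A_0'\cup F]$ by their heads and the columns by their tails. The matrix becomes block diagonal, with one possibly rectangular block per node. No link is a loop, so each block is a Cauchy matrix with distinct parameters. The determinant is thus nonzero exactly when all blocks are square. This says that $F$ is a flow which sends, for each port of $A_0'$, one unit from $r^+$ to the tail of that port.

Different sets $F$ contribute different monomials. By flow decomposition, the sum is therefore a nonzero polynomial if and only if $\phi(A_0')=|A_0'|$. So all minors of order larger than $\min\{|A|,\phi(A')\}$ vanish, and some minor of exactly that order has a nonzero polynomial of degree at most $2n^2$. Apply the Schwartz--Zippel lemma to this polynomial and to $\det M$.
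\end{proof}

The second lemma explains why the nodes are included in $\Gamma$. It is an instance of the principle that inversion preserves displacement rank~\cite{KKM79,GKO95}.

\begin{lemma}[Displacement]\label{lem:disp}
In a regular state, any two links $e,f$, active or not, satisfy
\[
(z_e-z_f)\,S[e,f]=S[e,\cN]\,S[\cN,f].
\]
\end{lemma}
\begin{proof}
Let $\bar K,\bar Y,\bar S$ be the restrictions of $K,Y,S$ to $\cL\times\cL$, and let $Z=\mathrm{diag}(z_e)_{e\in\cL}$. By the definition of $K$, we have $Z\bar K-\bar KZ=K[\cL,\cN]K[\cN,\cL]$. Since $Y$ vanishes outside $\cL$, the matrices $I-\bar K\bar Y$ and $I-\bar Y\bar K$ are invertible, and \eqref{eq:rec} gives
\begin{gather*}
(I-\bar K\bar Y)\bar S=\bar K=\bar S(I-\bar Y\bar K),\\
(I-\bar K\bar Y)S[\cL,\cN]=K[\cL,\cN],\qquad S[\cN,\cL](I-\bar Y\bar K)=K[\cN,\cL].
\end{gather*}
The diagonal matrices $Z$ and $\bar Y$ commute. Hence
\[
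(I-\bar K\bar Y)(Z\bar S-\bar SZ)(I-\bar Y\bar K)=(I-\bar K\bar Y)Z\bar K-\bar KZ(I-\bar Y\bar K)=Z\bar K-\bar KZ .
\]
Multiplying by the two inverses shows that $Z\bar S-\bar SZ=S[\cL,\cN]S[\cN,\cL]$.
\end{proof}

\begin{lemma}[Change of State]\label{lem:change}
Let two regular states, with matrices $Y,S$ and $Y',S'$, differ exactly in the set $J$ of links. Put $\Delta=(Y'-Y)[J,J]$. Then $\Omega=(\Delta^{-1}-S[J,J])^{-1}$ exists, and
\[
S'=S+S[\cdot,J]\,\Omega\,S[J,\cdot].
\]
\end{lemma}
\begin{proof}
We have $I-Y'K=(I-(Y'-Y)S)(I-YK)$. So $I-(Y'-Y)S$ is invertible, and $S'=S(I-(Y'-Y)S)^{-1}$. The determinant of $I-(Y'-Y)S$ equals that of $I-\Delta S[J,J]$, so $\Omega$ exists. The Woodbury identity gives $(I-(Y'-Y)S)^{-1}=I+I[\cdot,J]\,\Omega\,S[J,\cdot]$.
\end{proof}

\subsection{Fully Dynamic NMC Sketch}

A \emph{toggle} activates or deactivates one link. Let $a(v)$ be the number of active lanes of $v$. We call a sequence of toggles \emph{admissible} if it starts from the empty state and, at all times, the state is regular, the active lanes of each vertex form a prefix of its list, and $\sum_va(v)\le D$. We divide the toggles into \emph{phases} of length $B=\lceil n^{1-\eps}\rceil$.

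We cannot afford to write down $\Phi$ after every toggle, so we output its rank-one changes. Even a change of basis applied to one such vector would take quadratic time. The data structure therefore supports one basis change per phase itself.

\begin{theorem}\label{thm:sketch}
An admissible sequence of toggles can be processed online in $\Otil(n^{2-\eps})$ amortized time per toggle, after $O(n^3)$ initialization time, with the following interface.
\begin{enumerate}
\itemsep0em
\item At the start of each phase, the data structure outputs $\Phi$ and then receives two $w\times w$ matrices $P$ and $Q$.
\item After each toggle, it outputs a column vector $p$ and a row vector $q$ such that the toggle adds $pq$ to $\Phi$. It also outputs $Pp$ and $qQ$.
\end{enumerate}
\end{theorem}

Let $e_1,e_2,\dots$ be the links toggled in the current phase, and let $S_i$ be the matrix $S$ after $i$ of these toggles. The \emph{$S_i$-record} of a link $e$ consists of
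\[
S_i[e,\Gamma],\qquad S_i[\Gamma,e],\qquad S_i[e,e],\qquad S_i[e,\Gamma]\,Q,\qquad P\,S_i[\Gamma,e].
\]
We call the first three parts the \emph{row}, the \emph{column} and the \emph{diagonal entry} of $e$. By Lemma~\ref{lem:disp}, the records of two links $e,f$ determine $S_i[e,f]$ with $O(n)$ operations. A block of such entries takes one matrix product followed by entrywise divisions, where entries with $e=f$ are copied from the records.

\paragraph{The Cache.}
Let $g=\lceil n^{2/3+\eps}\rceil\le B/2$. Every vertex has a reference value $\hat a(v)$, initially zero, and between toggles we ensure that $|a(v)-\hat a(v)|<g$. A vertex $v$ is \emph{wide} if $\hat a(v)>B$ or $L_v>B$. In particular, $r$ is wide. The following links are \emph{required}:
\begin{itemize}
\itemsep0em
\item the first $\min\{n,\hat a(v)+g\}$ lanes of each vertex $v$, and
\item all arc links with a wide endpoint.
\end{itemize}
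We maintain the invariant that a \emph{cache} holds the $S_0$-record of every link that has been required at some moment of the current phase. This includes all lanes that were active when the phase began. In the first phase $S_0=K$, so the rows, columns and diagonal entries are known.

Further $S_0$-records will be computed from the following form of \eqref{eq:rec}:
\begin{align}
S_0[e,\Gamma]&=K[e,\Gamma]+\sum_{f\text{ after }e}K[e,f]\,y_f\,S_0[f,\Gamma],\label{eq:row}\\
S_0[\Gamma,e]&=K[\Gamma,e]+\sum_{f\text{ before }e}S_0[\Gamma,f]\,y_f\,K[f,e],\label{eq:col}\\
S_0[e,e]&=\sum_{f\text{ after }e}K[e,f]\,y_f\,S_0[f,e].\label{eq:diag}
\end{align}
Here $f$ ranges over the links that were active at the start of the phase, and $y_f=1/x_f$. Such a link is \emph{after} $e$ if its tail is the head of $e$, and \emph{before} $e$ if its head is the tail of $e$.

\paragraph{Handling a Toggle.}
The $i$-th toggle of a phase is processed in four steps.
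\begin{enumerate}
\itemsep0em
\item \textsc{Fetch}. Obtain the $S_0$-record of $e_i$ and save it until the end of the phase.
\item \textsc{Replay}. Compute the $S_{i-1}$-record of $e_i$ and the scalar $\Omega_i$ that Lemma~\ref{lem:change} gives for this toggle, and save both. Output $p=\Omega_iS_{i-1}[\Gamma,e_i]$ and $q=S_{i-1}[e_i,\Gamma]$. The vectors $Pp$ and $qQ$ are read from the same record.
\item \textsc{Refresh}. If $e_i$ is a lane of $v$ and now $|a(v)-\hat a(v)|=g$, set $\hat a(v)\gets a(v)$. In that case, add to the cache the $S_0$-records of all lanes of $v$ and all arc links with endpoint $v$.
\item \textsc{Rebuild}. If $i=B$, discard the cached records of links that are no longer required. Bring $\Phi$ and the remaining records from $S_0$ to $S_B$, and begin a new phase.
\end{enumerate}
The outputs are correct by Lemma~\ref{lem:change}. A link can become required only when some $\hat a(v)$ changes, and \textsc{Refresh} then caches it, so the invariant is preserved. It remains to implement the four steps.

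\begin{lemma}[Fetch and Replay]\label{lem:fetch}
\textsc{Fetch} and \textsc{Replay} take $\Otil(Bn)$ time.
\end{lemma}
\begin{proof}
Let $e=e_i$. If $e$ is a lane of $v$, then its position in the list is at most $a(v)+1\le\hat a(v)+g$, with the values taken before the toggle. So it is cached.

Suppose that $e=(u,v)$ is an arc link that is not cached. Then neither $u$ nor $v$ was wide at the start of the phase. Each of them had at most $B+g\le2B$ active lanes at that time, and these lanes are cached. The links after $e$ are lanes of $v$, and the links before $e$ are lanes of $u$. So \eqref{eq:row} and \eqref{eq:col} take $O(Bw)$ operations. The vectors $K[e,\Gamma]$ and $K[\Gamma,e]$ have at most $B+1$ nonzero entries. We can therefore also evaluate \eqref{eq:row} multiplied by $Q$, and \eqref{eq:col} multiplied by $P$, with $O(Bw)$ operations, using the last two parts of the cached records. Once the column of $e$ is known, each term of \eqref{eq:diag} takes $O(n)$ operations by Lemma~\ref{lem:disp}.

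For \textsc{Replay}, we pass from the $S_{j-1}$-record of $e$ to its $S_j$-record, for $j=1,\dots,i-1$ in turn. The saved $S_{j-1}$-record of $e_j$ gives us $S_{j-1}[e,e_j]$ and $S_{j-1}[e_j,e]$ with $O(n)$ operations. If $e=e_j$, both are the diagonal entry. Since
\[
S_j=S_{j-1}+S_{j-1}[\cdot,e_j]\,\Omega_j\,S_{j-1}[e_j,\cdot],
\]
each vector in the record of $e$ changes by a known multiple of the corresponding vector in the record of $e_j$, and the diagonal entry changes by a known scalar. This takes $O(w)$ operations for each $j$.
\end{proof}

\begin{lemma}[Refresh]\label{lem:refresh}
Refreshing a vertex $v$ takes $\Otil(n^{8/3})$ time.
\end{lemma}
\begin{proof}
First compute the rows of the arc links $(v,u)$ by \eqref{eq:row} and the columns of the arc links $(u,v)$ by \eqref{eq:col}, one $u$ at a time. Both sums run over lanes of $u$. At most $D$ lanes were active at the start of the phase, so this takes $O((D+n)w)$ operations.

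The rows of the arc links $(u,v)$ are all obtained from the same cached rows, namely those of lanes of $v$. Hence \eqref{eq:row} gives them by one product of matrices of order at most $w$. The same holds for the columns of the arc links $(v,u)$. Two more products give the rows of all lanes of $v$ from the rows of the links $(v,u)$, and their columns from the columns of the links $(u,v)$.

Next we evaluate \eqref{eq:diag}. For the links $(v,u)$ we do so term by term, with $O(Dn)$ operations in total. For the links $(u,v)$ we need the block of $S_0$ whose rows are the lanes of $v$ and whose columns are these links. For the lanes of $v$ we need the block whose rows are the links $(v,u)$ and whose columns are these lanes. By Lemma~\ref{lem:disp}, each block takes one product, after which the sums take $O(n^2)$ operations.

Finally, multiply the at most $3n$ new rows by $Q$ and the new columns by $P$. The total time is $\Otil(Dn+n^{2.38})=\Otil(n^{8/3})$.
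\end{proof}

\begin{lemma}[Rebuild]\label{lem:rebuild}
\textsc{Rebuild} takes $\Otil(n^{3-2\eps})$ time.
\end{lemma}
\begin{proof}
Let $\cC$ be the set of required links. It contains at most $D+2gn$ lanes. A wide vertex has $a(v)>B/2$ or $L_v>B$, so there are at most $(2D+w)/B$ wide vertices. Each is an endpoint of fewer than $2n$ arc links. Thus $|\cC|=O(n^{5/3+\eps})$.

Let $J$ be the set of links whose status differs from that at the start of the phase. Then $|J|\le B$, and we have saved their $S_0$-records. Compute $S_0[\cC,J]$, $S_0[J,\cC]$ and $S_0[J,J]$ by Lemma~\ref{lem:disp}, and then the matrix $\Omega$ of Lemma~\ref{lem:change}. By that lemma,
\[
S_B[\cC,\Gamma]=S_0[\cC,\Gamma]+\big(S_0[\cC,J]\,\Omega\big)S_0[J,\Gamma],
\]
and $S_B[\Gamma,\cC]$ and $S_B[\Gamma,\Gamma]$ are obtained in the same way. The diagonal entry of $e\in\cC$ increases by the product of row $e$ of $S_0[\cC,J]\Omega$ with $S_0[J,e]$, which takes $O(B)$ operations. When the new matrices $P$ and $Q$ arrive, two more products complete the records.

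We used one inversion of order at most $B$ and a constant number of products. In each product, one dimension is $O(n^{5/3+\eps})$ and the other two are at most $w$. The bound follows from \eqref{eq:omega}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
Each refresh of $v$ is preceded by at least $g$ toggles of lanes of $v$ since its previous refresh, or since the beginning. Each rebuild is preceded by the $B$ toggles of its phase. By Lemmas~\ref{lem:fetch}--\ref{lem:rebuild}, the amortized time per toggle is
\[
\Otil\big(Bn+n^{8/3}/g+n^{3-2\eps}/B\big)=\Otil(n^{2-\eps}).
\]
Filling the first cache costs no more than a rebuild.
\end{proof}

\subsection{The Algorithm}\label{sec:alg}

We now prove Theorem~\ref{thm:main}. We maintain $\delta$, the capacities of Theorem~\ref{thm:cap}, and the data structure of Theorem~\ref{thm:sketch}. After an update to $G$ we toggle its arc link, then deactivate lanes where $\kappa$ has decreased, and then activate lanes where it has increased. This restores the state of $G$ with at most $13$ toggles per update, amortized, and never makes more than $D$ lanes active.

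For $t\ne r$ and $L\le L_t$, let
\[
T_{t,L}=\Phi[\{\sigma_1,\dots,\sigma_L\},\{\tau_{t,1},\dots,\tau_{t,L}\}],\qquad T_t=T_{t,L_t}.
\]
Assume for now that the conclusion of Lemma~\ref{lem:rank} holds for all these matrices in every state that occurs. The sequence of toggles is then admissible, and in every state
\begin{equation}\label{eq:trunc}
\rank T_{t,L}=\min\{L,\rank T_t\}.
\end{equation}
In the state of $G$ we have $\rank T_t=\rho_t$ by \eqref{eq:phi}. So we can answer by \eqref{eq:answer}, provided that we maintain the ranks of all $T_t$. The method depends on the budget.

\paragraph{Sinks with $L_t\le B$.}
Initially $T_t=0$. After each toggle we pass the relevant parts of $p$ and $q$ to Lemma~\ref{lem:rankone}. This takes $O(L_t^2)=O(BL_t)$ operations.

\paragraph{Sinks with $L_t>B$.}
At the start of a phase, compute $\rho=\rank T_t$ from $\Phi$, and let $L=\min\{L_t,\rho+B\}$. A toggle changes the rank by at most one, so \eqref{eq:trunc} shows that $\rank T_{t,L}=\rank T_t$ throughout the phase. Compute invertible $P_t,Q_t$ with $P_tT_{t,L}Q_t=I_\rho\oplus0$.

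Choose the matrix $P$ so that $Pp$ lists, for all these sinks, the product of $P_t$ with the entries of $p$ at $\sigma_1,\dots,\sigma_L$. Likewise choose $Q$ so that $qQ$ lists the products of the entries of $q$ at $\tau_{t,1},\dots,\tau_{t,L}$ with $Q_t$. This is possible because $\sum_tL_t\le w$. The preparation takes $\Otil(n^{2.38})$ time per phase for all sinks together, which is less than a rebuild.

After $j$ toggles of the phase, the outputs of the data structure give us an $L\times j$ matrix $U$ and a $j\times L$ matrix $W$ with
\begin{equation}\label{eq:normal}
P_tT_{t,L}Q_t=(I_\rho\oplus0)+UW .
\end{equation}
Let $U_1$ be the first $\rho$ rows of $U$ and $U_2$ the remaining rows. Split the columns of $W$ into $W_1,W_2$ in the same way. Consider
\[
\begin{pmatrix}I_\rho&0&U_1\\0&0&U_2\\W_1&W_2&-I_j\end{pmatrix}
\qquad\text{and}\qquad
N_t=\begin{pmatrix}0&U_2\\W_2&-I_j-W_1U_1\end{pmatrix}.
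\]
In the left matrix, the Schur complement of $-I_j$ is the matrix \eqref{eq:normal}, and the Schur complement of $I_\rho$ is $N_t$. Therefore
\[
\rank T_t=\rho-j+\rank N_t .
\]
The matrix $N_t$ has order $L-\rho+j\le2B$ and is zero at the start of the phase. A toggle appends one row and one column to it, which can be computed with $O(BL_t)$ operations. We pad $N_t$ with zeros to order $2B$ and treat this as two updates in Lemma~\ref{lem:rankone}. The cost per toggle is $O(BL_t+B^2)=O(BL_t)$.

\paragraph{Running Time.}
Summed over all sinks, the ranks take $O(Bw)$ operations per toggle. Together with Theorems~\ref{thm:cap} and~\ref{thm:sketch}, this gives $\Otil(n^{2-\eps})$ amortized time per update. To preprocess a graph with $m$ arcs, we start from the empty graph, activate its $O(n^{5/3})$ lanes, and insert the arcs one by one. This takes $\Otil((m+n^{5/3})n^{2-\eps})$ time.

After every $n^3$ updates we preprocess the current graph again with fresh randomness, at negligible amortized cost. We call the time between two such restarts an \emph{epoch}. If a step cannot be carried out because our assumption has failed, we answer arbitrarily until the epoch ends.

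\paragraph{Correctness.}
First fix the updates of an epoch in advance. The toggles are a deterministic function of the initial graph and the updates, so $O(n^3)$ fixed states occur. In each of them we rely on Lemma~\ref{lem:rank} for at most $w$ matrices. We also rely on Lemma~\ref{lem:sample} once per update. By a union bound, all these events hold with probability $1-O(n^{3-\gamma})$, and then every answer is correct.

Now consider an adaptive adversary. Fix its random bits and the history before the epoch. Consider the updates that it would make in this epoch if it always received the true connectivity. This sequence does not depend on the random choices made for the epoch. With high probability we answer correctly along it, and then, by induction, it is the sequence that actually occurs. Running the algorithm on $G$ and on its reverse proves Theorem~\ref{thm:main}.

\section{Reporting a Cut with \texorpdfstring{$\Otil(n^{2-1/120})$}{Subquadratic} Update Time}

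We turn to Theorem~\ref{thm:report}. It suffices to find a set $X$ with $r\in X\ne V$ and $\lambda_r$ outgoing arcs. If $\lambda(G)$ is attained in the reverse graph, we output the complement of the set found there.

\subsection{Reading a Cut from the Sketch}

If $\lambda_r=\delta$, we take $X=V\setminus\{t\}$ for a vertex $t\ne r$ of in-degree $\delta$. Otherwise \eqref{eq:answer} supplies a sink $t$ with $\lambda(r,t)=\lambda_r<L_t$. Let $\Pi=\{\tau_{v,1}:v\ne r\}$.

\begin{lemma}[Correctness]\label{lem:cut}
Consider the state of a fixed graph $G$. Let $\lambda(r,t)<L\le L_t$ and $A=\{\sigma_1,\dots,\sigma_L\}$, and let $\xi$ be a uniformly random vector in the left kernel of $T_{t,L}$. With probability $1-O(n^3/|\FF|)$, the set
\[
X=\{r\}\cup\{v\notin\{r,t\}:\ \xi\,\Phi[A,\tau_{v,1}]\ne0\}
\]
has exactly $\lambda(r,t)$ outgoing arcs.
\end{lemma}
\begin{proof}
Lift the paths from Property~2 of Theorem~\ref{thm:cap} to a maximum flow from $r^+$ to $t^-$ in the active network. Let $R$ be the set of nodes reachable from $r^+$ in the residual graph. Then $t^-\notin R$, and exactly $\lambda(r,t)$ active links leave $R$. Every vertex $v$ has an unused active lane, so $v^-\in R$ implies $v^+\in R$.

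Let $X'=\{r\}\cup\{v:v^-\in R\}$. An arc $(u,v)$ leaving $X'$ has $u^+\in R$ and $v^-\notin R$, so at most $\lambda(r,t)$ arcs leave $X'$. Equality holds because $X'$ separates $r$ from $t$.

It remains to show that $X=X'$ with the stated probability. Let $A'=\{\tau_{t,1},\dots,\tau_{t,L}\}$ and $v\notin\{r,t\}$. By the augmenting path criterion, $\phi(A'\cup\{\tau_{v,1}\})$ exceeds $\phi(A')=\lambda(r,t)$ if and only if $v^-\in R$. Apply Lemma~\ref{lem:rank} to both sets of ports. Since $|A|>\lambda(r,t)$, we find that $v^-\in R$ if and only if $\Phi[A,\tau_{v,1}]$ lies outside the column space of $T_{t,L}$. The vector $\xi$ annihilates every column inside this space, and it annihilates a given column outside it with probability $1/|\FF|$. A union bound over $v$ finishes the proof.
\end{proof}

An epoch contains $\Otil(n^4)$ combinations of a graph, a sink $t$ and a value $L$. Against an oblivious adversary, all applications of the lemma thus succeed with high probability.

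\subsection{The Algorithm}

We run the algorithm of Section~\ref{sec:alg} and show how to compute $\xi\,\Phi[A,\Pi]$ after each update. Let $\theta=\lfloor n^{1-\eps/2}\rfloor\ge B$.

\paragraph{Sinks with $L_t\le\theta$.}
We take $L=L_t$. We maintain all these matrices $T_t$ by Lemma~\ref{lem:rankone}, and we maintain $\Phi[\{\sigma_1,\dots,\sigma_\theta\},\Pi]$ explicitly. This takes $O(\theta w)$ operations per toggle. Sampling $\xi$ and computing the product for the chosen sink take $O(\theta n)$ operations.

\paragraph{Sinks with $L_t>\theta$.}
We use $\rho,L,P_t,Q_t,U,W$ and $N_t$ from Section~\ref{sec:alg}. A phase is closed directly after its $B$-th toggle, so $j<B$ whenever we answer. For the chosen sink this gives $\lambda(r,t)\le\rho+j<\rho+B$. Hence $\lambda(r,t)<L$, as Lemma~\ref{lem:cut} requires.

At the start of the phase, compute $\Psi=P_t\Phi[A,\Pi]$ and split it into its first $\rho$ rows $\Psi_1$ and its remaining rows $\Psi_2$. Let $W_\Pi$ be the matrix whose rows are the vectors $q$ of this phase, restricted to $\Pi$. The current value of $P_t\Phi[A,\Pi]$ is then $\Psi+UW_\Pi$.

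A row vector $\eta=(\eta_1,\eta_2)$ lies in the left kernel of \eqref{eq:normal} if and only if $\chi=\eta U$ satisfies $\eta_1=-\chi W_1$ and $\chi W_2=0$. It follows that $(\eta_2,\chi)\mapsto(-\chi W_1,\eta_2)$ is a bijection from the left kernel of the unpadded matrix $N_t$ onto the left kernel of \eqref{eq:normal}. We sample $(\eta_2,\chi)$ uniformly using Lemma~\ref{lem:rankone}, dropping the padding coordinates. Then $\xi=\eta P_t$ is uniform in the left kernel of $T_{t,L}$. We never compute $\xi$ itself, and use instead
\[
\xi\,\Phi[A,\Pi]=\eta(\Psi+UW_\Pi)=-\chi\,(W_1\Psi_1)+\eta_2\Psi_2+\chi W_\Pi .
\]
The vectors $\chi$ and $\eta_2$ have length at most $B$, so this takes $O(Bn)$ operations once $W_1\Psi_1$ is known.

Each row of $W_1\Psi_1$ is the image of the corresponding vector $q$ under a linear map that is fixed at the start of the phase, and whose matrix can be computed in $\Otil(n^{2.38})$ time. For each sink with $L_t>\theta$, we run one further copy of the data structure of Theorem~\ref{thm:sketch}, with the same elements $x_e$ and the same toggles. We give it this map as its matrix $Q$, and it outputs the rows we need. There are at most $w/\theta$ such sinks, so the amortized update time is
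\[
\Otil\big(\theta n+(n/\theta)\,n^{2-\eps}\big)=\Otil(n^{2-\eps/2}).
\]
This proves Theorem~\ref{thm:report}.

\section{Concluding remarks and open problems}

Exact edge connectivity of a simple digraph can be maintained in truly subquadratic time, however large it is. As in the undirected case, setting singleton cuts aside leaves a problem of dimension $\Otil(n)$. In the directed case we keep it as a matrix, and stable vertex capacities make that matrix affordable. We close with three questions.

\begin{itemize}
\itemsep0em
\item[(1)] \emph{Is directed edge connectivity as easy to maintain as strong connectivity?} Even if the exponent of square matrix multiplication is $2$, our analysis gives only $n^{17/9+o(1)}$ update time.
\item[(2)] \emph{Can the arcs of a minimum cut be listed in subquadratic time?} Theorem~\ref{thm:report} returns the two sides of the cut, but not the arcs between them.
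\item[(3)] \emph{Is subquadratic update time possible for weighted digraphs?} Lemmas~\ref{lem:sample} and~\ref{lem:route} both depend on the absence of parallel arcs.
\end{itemize}

\small
\begin{thebibliography}{99}
\itemsep0em

\bibitem{AV14} A.~Abboud and V.~Vassilevska Williams. Popular conjectures imply strong lower bounds for dynamic problems. In \emph{FOCS}, 2014.

\bibitem{AHKR26} F.~Adena, M.~Henzinger, C.~Kern, and D.~Rutschmann. Incremental exact vertex connectivity. arXiv:2610.21531, 2026.

\bibitem{AJ23} S.~Akmal and C.~Jin. An efficient algorithm for all-pairs bounded edge connectivity. In \emph{ICALP}, 2023.

\bibitem{BNS19} J.~van den Brand, D.~Nanongkai, and T.~Saranurak. Dynamic matrix inverse: Improved algorithms and matching conditional lower bounds. In \emph{FOCS}, 2019.

\bibitem{CLN21} R.~Cen, J.~Li, D.~Nanongkai, D.~Panigrahi, K.~Quanrud, and T.~Saranurak. Minimum cuts in directed graphs via partial sparsification. In \emph{FOCS}, 2021.

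\bibitem{CQ21} C.~Chekuri and K.~Quanrud. Faster algorithms for rooted connectivity in directed graphs. In \emph{ICALP}, 2021.

\bibitem{CLL13} H.~Y. Cheung, L.~C. Lau, and K.~M. Leung. Graph connectivities, network coding, and expander graphs. \emph{SIAM J. Comput.}, 42(3), 2013.

\bibitem{Edm73} J.~Edmonds. Edge-disjoint branchings. In \emph{Combinatorial Algorithms}, 1973.

\bibitem{ET75} S.~Even and R.~E. Tarjan. Network flow and testing graph connectivity. \emph{SIAM J. Comput.}, 4(4), 1975.

\bibitem{FF09} G.~S. Frandsen and P.~F. Frandsen. Dynamic matrix rank. \emph{Theoret. Comput. Sci.}, 410(41), 2009.

\bibitem{Gab95} H.~N. Gabow. A matroid approach to finding edge connectivity and packing arborescences. \emph{J. Comput. Syst. Sci.}, 50(2), 1995.

\bibitem{GS13} H.~N. Gabow and P.~Sankowski. Algebraic algorithms for $b$-matching, shortest undirected paths, and $f$-factors. In \emph{FOCS}, 2013.

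\bibitem{GNT20} M.~Ghaffari, K.~Nowicki, and M.~Thorup. Faster algorithms for edge connectivity via random 2-out contractions. In \emph{SODA}, 2020.

\bibitem{GKO95} I.~Gohberg, T.~Kailath, and V.~Olshevsky. Fast Gaussian elimination with partial pivoting for matrices with displacement structure. \emph{Math. Comp.}, 64(212), 1995.

\bibitem{GHN23} G.~Goranci, M.~Henzinger, D.~Nanongkai, T.~Saranurak, M.~Thorup, and C.~Wulff-Nilsen. Fully dynamic exact edge connectivity in sublinear time. In \emph{SODA}, 2023. arXiv:2302.05951.

\bibitem{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. In \emph{STOC}, 2015.

\bibitem{IMH82} O.~H. Ibarra, S.~Moran, and R.~Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. \emph{J. Algorithms}, 3(1), 1982.

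\bibitem{KKM79} T.~Kailath, S.-Y. Kung, and M.~Morf. Displacement ranks of matrices and linear equations. \emph{J. Math. Anal. Appl.}, 68(2), 1979.

\bibitem{KS23} A.~Karczmarz and M.~Smulewicz. On fully dynamic strongly connected components. In \emph{ESA}, 2023.

\bibitem{KL98} D.~R. Karger and M.~S. Levine. Finding maximum flows in undirected graphs seems easier than bipartite matching. In \emph{STOC}, 1998.

\bibitem{KT19} K.~Kawarabayashi and M.~Thorup. Deterministic edge connectivity in near-linear time. \emph{J. ACM}, 66(1), 2019.

\bibitem{KK26} Y.~Kenneth-Mordoch and R.~Krauthgamer. Fully dynamic edge connectivity in $\Otil(n^{12/13})$ time. arXiv:2607.10689, 2026.

\bibitem{LU18} F.~Le Gall and F.~Urrutia. Improved rectangular matrix multiplication using powers of the Coppersmith--Winograd tensor. In \emph{SODA}, 2018.

\bibitem{LR83} G.~Lotti and F.~Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 23, 1983.

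\bibitem{San04} P.~Sankowski. Dynamic transitive closure via dynamic matrix inverse. In \emph{FOCS}, 2004.

\bibitem{Tho07} M.~Thorup. Fully-dynamic min-cut. \emph{Combinatorica}, 27(1), 2007.

\bibitem{dVC25} T.~de Vos and A.~B.~G. Christiansen. Tree-packing revisited: Faster fully dynamic min-cut and arboricity. In \emph{SODA}, 2025.

\end{thebibliography}

\end{document}
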